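# Jeśmanowicz' conjecture holds for all but finitely many primitive Pythagorean triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b,c>1$ be coprime integers with $a^2+b^2=c^r$ and $r\ge2$. We prove that if $c^r$ exceeds an effectively computable absolute constant, then $(2,2,r)$ is the only solution of $a^x+b^y=c^z$ in positive integers. Up to a finite computation, this settles Jeśmanowicz' conjecture for primitive triples and Terai's conjecture for all signatures $(2,2,r)$. We also bound effectively, for every fixed $c$, the pairs $(a,b)$ for which $a^x+b^y=c^z$ has two solutions.

## 1. Introduction

Let $a,b,c>1$ be pairwise coprime integers, and consider the equation
$$a^x+b^y=c^z \tag{1}$$
in positive integers. Miyazaki and Pink [MP1] proved that (1) has at most two solutions unless $\{a,b\}=\{3,5\}$ and $c=2$. Scott and Styer [SS] conjecture that it has at most one, outside an explicit list of triples.

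The best known case of this problem is the conjecture of Jeśmanowicz [J] from 1956: if $a^2+b^2=c^2$, then $(2,2,2)$ is the only solution. Write the triple as $(m^2-n^2,\,2mn,\,m^2+n^2)$. The known cases, surveyed in [LSS], include:

- $n=1$ (Lu), $n=2$ (Terai), and $m=n+1$ (Dem'janenko);
- $m^2-n^2\equiv\pm1$ or $m^2+n^2\equiv1 \pmod{2mn}$ (Miyazaki);
- $mn\equiv2\pmod4$, provided that $m+n$ has a prime factor $\not\equiv1\pmod{16}$ (Han and Yuan) or that $m>30.8n$ (Le);
- triples with a leg at most $10^6$ (Styer [St]).

Terai [T] extended the conjecture to other signatures, the most studied being $a^2+b^2=c^r$. Here finiteness of the set of exceptions was proved by Luca [Lu] in the family $c=m^2+1$. Cipu and Mignotte [CM] proved it for solutions with $x,y,z>1$ when $r$ is odd and $(a,b)\equiv(2,3)\pmod4$. Each of these results restricts the triple. We remove the restrictions.

**Theorem 1.** *There is an effectively computable absolute constant $C_0$ with the following property. Let $a,b,c>1$ be pairwise coprime integers with $a^2+b^2=c^r$ for some integer $r\ge2$. If $c^r>C_0$, then $(2,2,r)$ is the only solution of (1).*

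The solutions of (1) are effectively bounded for each triple [HL]. So Theorem 1 reduces these conjectures to a finite computation, as Tijdeman's theorem did for Catalan's conjecture. We do not compute $C_0$, and we do not treat non-primitive triples.

Our second result concerns arbitrary triples. Le and Miyazaki [LM] proved that for fixed $c$, only finitely many pairs $(a,b)$ give two solutions of (1). Their proof is ineffective. An effective version is Step 2 of Problem 2 in [MP3], and was known only for special values of $c$; see [MSS].

**Theorem 2.** *If (1) has two solutions, then $\max(a,b)$ is bounded by an effectively computable function of $c$.*

**Method.** Sections 4 and 5 use a form of the Thue–Siegel principle (cf. [Bo]) in which the known solution serves as the anchor. Together with linear forms in logarithms, it shows that a large counterexample to Theorem 1 has $x\ll\log c$, and that $D=rx-2z$ is small compared with $rx$. Since $c^D\equiv1\pmod b$, the number $c$ is then $b$-adically close to a root of unity of small order. Sections 6 and 7 exploit this by two versions of Runge's method, both sharp enough in the exponents to contradict $x\ll\log c$. Theorem 2 uses Runge's method on a surface, in the spirit of Levin [Lev].

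## 2. Quoted results

All implied constants are effective. Outside Section 3 they are absolute. We write $|G|$ for the largest absolute value of a coefficient of a polynomial $G$. Besides Zsigmondy's theorem on primitive divisors, we use the following.

**Siegel's lemma** [BG, Lemma 2.9.1]. A system of $m$ homogeneous linear equations in $n>m$ unknowns, with integer coefficients bounded by $H\ge1$, has a nonzero integer solution bounded by $(nH)^{m/(n-m)}$.

**Roth's lemma** [BG, Lemma 6.3.7]. Let $0\ne P\in\mathbb Z[X,X']$ have partial degrees at most $n,n'$, where $n,n'\ge1$. Let $\xi,\xi'\in\mathbb Q$ have logarithmic heights $h,h'$, and let $0<\sigma\le1/2$. Suppose that
$$n'\le\sigma n,\qquad \log|P|+8n\le\sigma\min(nh,n'h').$$
Then some derivative of $P$ of order $(k,k')$ with $k/n+k'/n'\le4\sqrt\sigma$ is nonzero at $(\xi,\xi')$.

**Two logarithms.** For coprime integers $a,c\ge3$ and positive integers $x,z$, [La, Corollary 2] gives
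$$-\log|z\log c-x\log a|\ll\log a\,\log c\,\log^2\Big(2+\frac x{\log c}+\frac z{\log a}\Big).\tag{2}$$
If $\xi\in\mathbb Q(i)$ has modulus $1$ and is not a root of unity, and $k\ge2$, then [LMN] (see [Bu, Theorem 2.6]) gives
$$-\log|\xi^k-1|\ll\max(1,h(\xi))\log^2k.\tag{3}$$

**Skolem's theorem** (made explicit by Walsh [W]). If $P\in\mathbb Z[X,Y]$ is irreducible over $\mathbb Q$ and $P(0,0)=0$, then the solutions of $P(a,b)=0$ in coprime integers are effectively bounded.

## 3. Fixed exponents, and the proof of Theorem 2

**Lemma 3.** *Fix positive integers $x_1,y_1,x_2,y_2,m,n$ with $(x_1,y_1)\ne(x_2,y_2)$, and a rational $\lambda>0$. The coprime integers $a,b>1$ satisfying*
$$(a^{x_1}+b^{y_1})^n=\lambda\,(a^{x_2}+b^{y_2})^m\tag{4}$$
*are effectively bounded.*

*Proof.* For fixed $a>1$, the two sides of (4) are polynomials in $b$ with different sets of roots. The same holds with $a$ and $b$ interchanged. So it suffices to bound $\min(a,b)$. Put $\alpha=nx_1-mx_2$ and $\beta=my_2-ny_1$.

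Suppose that $\beta=0$; the case $\alpha=0$ is symmetric. Then
$$(1+a^{x_1}b^{-y_1})^n=\lambda(1+a^{x_2}b^{-y_2})^m.$$
Hence $a$ divides the numerator of $\lambda-1$, and we may assume $\lambda=1$. If $x_1\ne x_2$, reduction modulo $a^{\min(x_1,x_2)+1}$ gives $a\mid mn$. If $x_1=x_2$ and, say, $y_1<y_2$, then $n>m$ and the left side is larger than the right.

Now let $\alpha\beta\ne0$. Interchanging the two sides of (4), we may assume $\alpha>0$. If $\beta<0$, comparing sizes in (4) gives $\min(a,b)\le2^m\lambda$. So let $\beta>0$.

On the curve (4) put $s_i=a^{x_i}/(a^{x_i}+b^{y_i})$. Then
$$a^\alpha=\lambda\,\frac{s_1^n}{s_2^m},\qquad b^\beta=\lambda^{-1}\frac{(1-s_2)^m}{(1-s_1)^n}.\tag{5}$$
Substituting (5) in the $\alpha\beta$-th power of $a^{x_1}/b^{y_1}=s_1/(1-s_1)$ gives $f_1(s_1)=f_2(s_2)$, where
$$f_1(s)=\lambda^{x_1\beta+y_1\alpha}s^{mx_2\beta}(1-s)^{my_2\alpha},\qquad f_2(s)=s^{mx_1\beta}(1-s)^{my_1\alpha}.$$
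Each $f_i$ has exactly one critical point outside $\{0,1\}$. It is simple, and there $f_i$ attains its maximum $v_i$ on $[0,1]$. For $0<v<v_i$, let $\phi_i^-(v)<\phi_i^+(v)$ be the two solutions of $f_i(s)=v$ in $(0,1)$.

If $\min(a,b)$ is large, (5) shows that $s_1$ is near $1$ and $s_2$ is near $0$. Near our point, the complex curve is therefore parametrised by $v=f_1(s_1)$, through $s_1=\phi_1^+(v)$, $s_2=\phi_2^-(v)$ and (5).

Continue this parametrisation once around a circle in $\operatorname{Re}v>0$ enclosing both $v_1$ and $v_2$. This interchanges $\phi_i^+$ and $\phi_i^-$ for each $i$. Then let $v$ decrease to $0$. Now $s_1\to0$ and $s_2\to1$, so by (5) the point of the curve tends to the origin.

Thus the irreducible factor of (4) that vanishes at our point also vanishes at the origin. Skolem's theorem completes the proof. ∎

*Proof of Theorem 2.* Let $(x_i,y_i,z_i)$, $i=1,2$, be distinct solutions with $z_1\le z_2$. By [MP3, Lemma 4.8] (see also [LM, Lemma 2.1]), $x_1,y_1,x_2,y_2$ are effectively bounded in terms of $c$, so we may fix them. By [HL, Lemma 3.3], $\Delta=|x_1y_2-x_2y_1|$ is nonzero.

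Put $A=\log a$, $B=\log b$ and $h_i=z_i\log c$. Both $a^\Delta$ and $b^\Delta$ are $\pm1$ modulo $c^{z_1}$. Hence $A,B,h_1,h_2$ have bounded ratios, and we may assume that they are all large. Also
$$h_1h_2>\max(x_1y_2,x_2y_1)AB\ge(\Delta+1)AB.\tag{6}$$

Let $\mathcal R=\mathbb Z[X^{\pm1},Y^{\pm1}]$, $P_i=X^{x_i}+Y^{y_i}$ and $N=8\Delta$. Let $I$ be the ideal generated by the products $P_1^iP_2^j$ with $ih_1+jh_2\ge(N+1)h_2$. The abelian group $\mathcal R/(P_1,P_2)$ is generated by $\Delta$ monomials. So $\mathcal R/I$ is generated by at most
$$\Delta(N+3)^2h_2^2/(2h_1h_2)$$
elements. There are at least $N^2h_2^2/(2AB)$ monomials $X^kY^l$ with $k,l\ge0$ and $kA+lB\le Nh_2$. By (6) this number is larger. Hence some nonzero integer combination $G$ of these monomials lies in $I$.

There are only finitely many possibilities for $I$ and for the set of monomials, so $G$ can be taken from a computable finite list. The integer $G(a,b)$ is $O(e^{Nh_2})$, and it is divisible by a power of $c$ that is at least $e^{(N+1)h_2}$. Thus $G(a,b)=0$.

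On each component of $G=0$, the functions $P_1,P_2$ are algebraically dependent. Hence $R(c^{z_1},c^{z_2})=0$ for a nonzero polynomial $R$ from a computable finite list. Two terms of this vanishing sum have bounded ratio. So $nz_1-mz_2=k$ with bounded integers $m,n,k$ and $(m,n)\ne(0,0)$. Since $z_1,z_2$ are large, we may take $m,n>0$. Now apply Lemma 3 with $\lambda=c^k$. ∎

## 4. A Thue–Siegel inequality

Let $\rho\ge1$. Call a form $F\in\mathbb Z[X,Y]$ *admissible* if $1\le\deg F\le\rho$, $|F|\le4^\rho$ and $XY\nmid F$.

Let $F$ be admissible of degree $d$. Interchanging the variables if necessary, assume $Y\nmid F$. The forms
$$F^iX^uY^{n-di-u}\qquad(0\le u<d,\ \ di+u\le n)\tag{7}$$
are a basis of the rational forms of degree $n$. In this basis, the coordinates of the monomials have size $e^{O(\rho n)}$ and a common denominator $e^{O(\rho n)}$.

To see this, put $Y=1$. The coefficient of $F^i$ in the expansion of a polynomial $P$ is $[P/F^i]-F[P/F^{i+1}]$, where brackets denote the polynomial part at infinity. The coefficient of $X^{-di-k}$ in $F^{-i}$ is $e^{O(\rho(i+k))}$ by Cauchy's inequality. Its denominator divides the $(i+k)$-th power of the leading coefficient of $F$.

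**Proposition 4.** *Let $(p,q)$ and $(p',q')$ be pairs of coprime positive integers with $p'<q'$. Put $h=\log\max(p,q)$ and $h'=\log q'$, and assume $h>0$. For $0\le j\le3$, let $F_j$ be admissible with $F_j(p,q)\ne0$, and let $F_j'\in\{X,Y,Y-X\}$. Put*
$$\lambda_0=h\deg F_0-\log|F_0(p,q)|,\qquad\lambda_0'=h'-\log F_0'(p',q').$$
*Let $N_1,N_2,N_3$ be pairwise coprime positive integers. For $j\ge1$, let $e^{\lambda_j}$ and $e^{\lambda_j'}$ be powers of $N_j$ dividing $F_j(p,q)$ and $F_j'(p',q')$ respectively. Then*
$$\sum_{j=0}^3\frac{\lambda_j\lambda_j'}{\deg F_j}\le\Big(2+O\Big(\rho\Big(\frac1h+\frac h{h'}\Big)^{1/3}\Big)\Big)hh'.$$

*Proof.* Put $\theta_j=\lambda_j\lambda_j'/(hh'\deg F_j)$. Discard the indices with $\theta_j\le0$, and let $\Theta$ be the sum of the remaining $\theta_j$. Put
$$\varepsilon=C_2\,\rho\,(1/h+h/h')^{1/3},\qquad\sigma=\big(\varepsilon/(C_1\rho)\big)^2,$$
where $C_1$ is a large constant and $C_2$ is large in terms of $C_1$.

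We have $\lambda_j\le h\deg F_j+O(\rho)\ll\rho h$ and $0\le\lambda_j'\le h'$. Thus $\Theta\ll1+\rho/h$, which suffices if $\varepsilon>1$. So assume $\varepsilon\le1$, and suppose for a contradiction that $\Theta\ge2+4\varepsilon$.

Let $W$ be large in terms of all the data, and put
$$n=\lfloor W/h\rfloor,\qquad n'=\lfloor W/h'\rfloor,\qquad W_j=(2+\varepsilon)W\theta_j/\Theta .$$
Let $I_j(V)$ be the ideal of $\mathbb Q[X,Y,X',Y']$ generated by the products $F_j(X,Y)^iF_j'(X',Y')^{i'}$ with $i\lambda_j+i'\lambda_j'\ge V$. In each bidegree, it is spanned by those products of basis elements (7), for $F_j$ and for $F_j'$, whose exponents satisfy this inequality.

We seek $G$ of bidegree $(n,n')$ lying in every $I_j(W_j)$. There are at least $W^2/(hh')$ unknown coefficients. As $W\to\infty$, the number of conditions is at most
$$(1+o(1))\sum_j\frac{W_j^2\deg F_j}{2\lambda_j\lambda_j'}=(1+o(1))\frac{(2+\varepsilon)^2}{2\Theta}\,\frac{W^2}{hh'}\le\Big(1-\frac\varepsilon5\Big)\frac{W^2}{hh'}.$$
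Siegel's lemma gives such a $G\ne0$ with integer coefficients and $\log|G|\ll\rho n/\varepsilon$.

By the choice of $C_2$, Roth's lemma applies to $G(X,1,X',1)$ at $(p/q,p'/q')$. It gives a divided derivative $G^*$ of $G$, of order $(k,k')$ in $(X,X')$, such that $kh+k'h'\le4\sqrt\sigma\,W$ and
$$\Gamma=G^*(p,q,p',q')$$
is a nonzero integer. We still have $\log|G^*|\ll\rho n/\varepsilon$. Moreover $G^*\in I_j(W_j^*)$, where $W_j^*=W_j-k\lambda_j-k'\lambda_j'$. By the choice of $C_1$,
$$\sum_jW_j^*\ge(2+\varepsilon/2)W.$$
Here and below, $W_j^*=0$ for a discarded index.

Expanding $G^*$ in the basis attached to $j=0$ gives
$$\log|\Gamma|\le2W-W_0^*+O(\rho n/\varepsilon).$$
For $j\ge1$, the corresponding expansion shows that $\Gamma$, multiplied by a denominator $e^{O(\rho n)}$, is divisible by a power of $N_j$ that is at least $e^{W_j^*}$. Since the $N_j$ are coprime,
$$\log|\Gamma|\ge W_1^*+W_2^*+W_3^*-O(\rho n).$$
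Comparing the two bounds gives $\varepsilon^2\ll\rho/h\le\varepsilon^3/C_2^3$, which is false for large $C_2$. ∎

## 5. The shape of a large counterexample

From now on $a^2+b^2=c^r$, and $(x,y,z)\ne(2,2,r)$ solves (1). By symmetry we assume $a^x>b^y$. Put
$$A=\log a,\quad B=\log b,\quad\Lambda=\log c,\quad L=\tfrac r2\Lambda,$$
$$\tau=L-A>0,\qquad M=rx,\qquad\ell=\log M.$$
Then $z\Lambda=xA+O(1)$. We assume that $L$ exceeds a sufficiently large absolute constant, and we shall reach a contradiction.

### 5.1. The legs

The number $c$ is odd, since $a^2+b^2\not\equiv0\pmod4$. Factorisation in $\mathbb Z[i]$ shows that $a+bi$ is a unit times $(p+qi)^r$, where $p,q$ are coprime positive integers and $c=p^2+q^2$.

For $\xi=(p+qi)/(p-qi)$ we have $|\xi^{2r}-1|=4ab/c^r$. By (3),
$$\max(L-A,\,L-B)\ll\Lambda\log^2r\ll Lr^{-1/2}.\tag{8}$$

We have $a=|F(p,q)|$, where $F$ is the real or the imaginary part of $(X+iY)^r$. The form $F$ is squarefree, and it is reducible over $\mathbb Z$:

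- the imaginary part is divisible by $Y$;
- for odd $r$, the real part is divisible by $X$;
- for even $r$, the real part is a difference of two squares.

This gives $F=F_1F_2$ with coprime factors of degrees $r_1,r_2\ge1$. Neither factor is divisible by $XY$, and $F$ has Mahler measure at most $2^r$. So both factors are admissible with $\rho=r$.

Put $h=\log\max(p,q)=\Lambda/2+O(1)$. Let $R\neq0$ be the resultant of $F_1$ and $F_2$, so that $|R|\le e^{O(r^2)}$. Both $RX^{r-1}$ and $RY^{r-1}$ are combinations of $F_1,F_2$ with integer forms whose coefficients are $e^{O(r^2)}$. Hence the greatest common divisor of $F_1(p,q)$ and $F_2(p,q)$ divides $R$. For the same reason, after renumbering,
$$\log|F_2(p,q)|=r_2h+O(r^2),\qquad\log|F_1(p,q)|=r_1h-\tau+O(r^2).\tag{9}$$

In particular $A\ge h-O(r^2)$, and the same argument applies to $B$. Using this for bounded $r$ and (8) for large $r$, we obtain
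$$A\gg L,\qquad B\gg L.\tag{10}$$

### 5.2. Bounds for $x$ and $y$

Apply Proposition 4 with $\rho=1$ to the pairs $(b^2,c^r)$ and $(b^y,c^z)$. Their heights are $2L$ and $h'=z\Lambda\asymp xL$. For $(N_1,N_2,N_3)=(a,b,c)$, take $F_j=F_j'$ equal to $Y-X$, $X$, $Y$ respectively. Take $F_0=Y-X$ and $F_0'=X$. The sum in the proposition is
$$2xA^2+2yB^2+2Lh'+2\tau(h'-yB)=4Lh'+2yB(A+B-L)+O(L).$$
Since $\max(A,B)=L+O(1)$, (10) gives $A+B-L\gg L$. Therefore
$$y/x\ll(1/L+1/x)^{1/3}.$$

If $x$ exceeds a suitable constant, it follows that $b^y\le c^{z/2}$, and so $0<z\Lambda-xA\le2c^{-z/2}$. As $z/A\asymp x/\Lambda$, (2) gives $x/\Lambda\ll\log^2(2+x/\Lambda)$. Hence $x\ll\Lambda$. This bound is trivial for bounded $x$. In all cases,
$$x\ll\Lambda,\qquad L\gg M,\qquad y\ll x^{2/3}.\tag{11}$$

### 5.3. A bound for $\tau$

Now apply Proposition 4 with $\rho=r$ to the pairs $(p,q)$ and $(b^y,c^z)$, with the following data.

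- For $j=1,2$, take the factors $F_j$ of Section 5.1 and $F_j'=Y-X$. Choose coprime divisors $N_j$ of $F_j(p,q)$ whose product is the least common multiple of these two values. Take $\lambda_j=\log N_j=\log|F_j(p,q)|+O(r^2)$ and $\lambda_j'=x\lambda_j$.
- Take $F_3=X^2+Y^2$, $F_3'=Y$, $N_3=c$, $\lambda_3=\Lambda\ge2h$ and $\lambda_3'=h'$.
- Take $F_0=F_1$ and $F_0'=X$. Then $\lambda_0=\tau+O(r^2)$ and $\lambda_0'=h'-yB$.

We have $h'=x(rh-\tau)+O(rx)$ and $\tau\ll rh$. By (9), up to an error $r^{O(1)}(xh+yh^2)$, the sum in the proposition is at least
$$\frac{x(r_1h-\tau)^2}{r_1}+xr_2h^2+hh'+\frac{x\tau(rh-\tau)}{r_1}=hh'+xh(rh-\tau)+\frac{r_2}{r_1}xh\tau .$$
Up to the same error, this equals $2hh'+(r_2/r_1)xh\tau$. The extra term is the gain from the reducibility of $F$.

By (10) and (11), $1/h+h/h'\ll1/x$ and $y\ll x^{2/3}$. The proposition therefore gives $\tau/L\ll r^Cx^{-1/3}$ for an absolute constant $C\geq0$. Multiply this by the $(2C+1)$-th power of the bound $\tau/L\ll r^{-1/2}$ from (8). We obtain
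$$\tau/L\ll M^{-\delta},\qquad\delta=1/(6C+6).\tag{12}$$

### 5.4. The remaining range

If $M$ is bounded, so are $r,x,y,z$. Lemma 3, applied to $(a^2+b^2)^z=(a^x+b^y)^r$, then bounds $L$. So we may assume that $M$ is as large as we wish. From now on, $o(1)$ denotes a quantity tending effectively to $0$ as $M\to\infty$.

We claim that $y<x$. For large $x$ this follows from (11). If $x$ is bounded, then $r$ is large, and $yB<xL$ together with (8) gives $y\le x$.

Suppose that $y=x$. Then every prime factor of $a^x+b^x$ divides $a^2+b^2$. For $x=1$ this is impossible, because $c$ is odd and prime to $ab$. For $x\ge3$ it contradicts Zsigmondy's theorem for $a^{2x}-b^{2x}$. For $x=2$ we get the excluded solution. This proves the claim.

Define
$$D=rx-2z,\qquad w=2z-ry=r(x-y)-D.$$
Since $x>y\ge1$, we have $c^{rx/2}\ge a^x+b^x>c^z$, so $D\ge1$. The two equations give
$$c^D=\Big(1-\frac{b^y}{c^z}\Big)^2\Big(1-\frac{b^2}{c^r}\Big)^{-x}.\tag{13}$$
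Taking logarithms,
$$D\Lambda\le2x\tau\le D\Lambda+\log4\le2D\Lambda.$$
With (8), (11) and (12), this yields
$$D\ll\tau\le D\Lambda/x,\qquad D\ll x\ell^2,\qquad D/r\ll xM^{-\delta}.\tag{14}$$
Since $x-y\gg x$, it follows that $w\ge1$. Since $\tau\gg1$ and $b^2=c^r(1-e^{-2\tau})$, we also have
$$B=L-O(1).\tag{15}$$

Finally, put
$$g=\gcd(2D,w),\qquad E=2D/g.$$
We treat the cases $E>\ell^3$ and $E\le\ell^3$ separately.

## 6. The case $E>\ell^3$

Here $D>\ell^3/2$, so $x\gg\ell$ and $\tau\gg\ell^3$ by (14). Put
$$\mu=48\lceil D/r\rceil,\qquad K=\lceil\mu/y\rceil\le\mu .$$
By (14), $\mu=o(x)$ and $D=o(z)$.

Let $\mathcal I$ be the set of integer triples $\nu=(i,k,l)$ with
$$0\le i<\mu,\qquad0\le k<K,\qquad0\le Dl-zk<48D.$$
It has $48\mu K$ elements, and $0\le l\le M^{O(1)}$. Put $n_\nu=i-xl$. These integers are distinct: $n_\nu$ determines $(i,l)$ because $\mu\le x$, and $l$ determines $k$ because $48D\le z$.

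Define
$$\phi_\nu(T,S)=(1-T)^{n_\nu}S^k(1-S)^{2l}\in\mathbb Z[[T,S]].$$
By (13), the value of this rational function at $(t,s)=(b^2/c^r,\,b^y/c^z)$ is
$$\phi_\nu(t,s)=(a^2/c^r)^i\,b^{yk}c^{Dl-zk}.\tag{16}$$
We have $yk<\mu$ and $48D\le r\mu$. So $c^{r\mu}\phi_\nu(t,s)$ is a positive integer at most $e^{5\mu L}$.

**The auxiliary function.** We require $G=\sum\gamma_\nu\phi_\nu$ to lie in the ideal $(T^{4\mu},S^{6K})$. This imposes $24\mu K$ linear conditions, with integer coefficients of size $e^{O(\mu\ell)}$. Siegel's lemma gives integers $\gamma_\nu$, not all zero, with $|\gamma_\nu|\le e^{O(\mu\ell)}$.

The operator $\partial=(T-1)\,\partial/\partial T$ satisfies $\partial\phi_\nu=n_\nu\phi_\nu$. For $0\le j\le\mu$ we have $\partial^jG\in(T^{3\mu},S^{6K})$. After multiplication by a power of $1-T$, this is an ideal membership in $\mathbb Z[T,S]$. Since $b$ is prime to $ac$, the integer $c^{r\mu}\partial^jG(t,s)$ is divisible by $b^{6\mu}$.

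Its absolute value is at most $e^{5\mu L+O(\mu\ell)}$, which is less than $b^{6\mu}$ by (11) and (15). So it vanishes. With $\beta_\nu=\gamma_\nu\phi_\nu(t,s)$, we have shown that
$$\sum_\nu\beta_\nu n_\nu^j=0\qquad(0\le j\le\mu).\tag{17}$$

**Many terms have nearly the same size.** Number the indices so that $|\beta_1|\ge|\beta_2|\ge\cdots$. Let $P(X)=\prod_{\nu=2}^{\mu}(X-n_\nu)$. By (17), $\sum\beta_\nu P(n_\nu)=0$. Since $P(n_1)$ is a nonzero integer,
$$0<|\beta_1|\le e^{O(\mu\ell)}|\beta_{\mu+1}|.$$
Let $\mathcal J$ consist of the first $\mu+1$ indices. For these $\gamma_\nu\ne0$. Hence the numbers $\log\phi_\nu(t,s)$ with $\nu\in\mathcal J$ lie in an interval of length $O(\mu\ell)$.

**Counting these terms.** By (15) and (16),
$$\log\phi_\nu(t,s)=\tfrac12\kappa\Lambda-2i\tau+O(\mu),\qquad\text{where }\kappa=2Dl-wk.\tag{18}$$
So the values of $\kappa$ on $\mathcal J$ lie in an interval of length
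$$\ll\mu(\tau+\ell)/\Lambda\ll\mu D/x=o(D).\tag{19}$$
In particular, each $k$ occurs in $\mathcal J$ with at most one $l$. As $K\le\mu$, two elements of $\mathcal J$ share the same $(k,l)$ and have different $i$. Then (18) gives $\tau\ll\mu\ell$.

By (14), it follows that $D\ll(1+D/r)\ell$. Since $D>\ell^3/2$, we deduce
$$r\ll\ell,\qquad\mu\gg\ell^2,\qquad E+\mu\ll D\ll\ell xM^{-\delta}.\tag{20}$$

Now count $\mathcal J$ more precisely.

- The integer $\kappa$ is a multiple of $g=2D/E$. By (19) it takes $O(1+\mu E/x)$ values.
- Each $\kappa$ determines $k$ modulo $E$, so it arises from $O(1+\mu/E)$ pairs $(k,l)$.
- By (18), each pair $(k,l)$ occurs with $O(1+\mu\ell/\tau)$ values of $i$. This is $O(\ell)$, since $\tau\gg D\gg\mu$.

Multiplying these bounds and dividing by $\mu$ gives
$$1\ll\ell\Big(\frac1\mu+\frac1E+\frac Ex+\frac\mu x\Big).$$
The right side is $o(1)$, by (20) and $E>\ell^3$. This is a contradiction.

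## 7. The case $E\le\ell^3$

Put $f=w/g$, so that $1\le f\le M$. In this section let
$$\eta=\sqrt c,\qquad t=b/\eta^r,\qquad u=\eta^g.$$
Then $u^E=c^D$ and $t^yu^{-f}=b^y/c^z$. So (13) says that $\Psi(t,u)=0$, where
$$\Psi(T,U)=U^E(1-T^2)^x-(1-T^yU^{-f})^2 .$$

### 7.1. The branches at $T=0$

Modulo $T$, the polynomial $U^{2f}\Psi$ equals $U^{2f}(U^E-1)$. These two factors generate the unit ideal of $\mathbb Z[U]$. Hensel's lemma gives
$$U^{2f}\Psi=(1-T^2)^x\,\Phi_0\Phi_1,$$
with monic $\Phi_0,\Phi_1\in\mathbb Z[[T]][U]$ reducing to $U^{2f}$ and $U^E-1$ respectively. Write
$$\Phi_1=\prod_{\zeta^E=1}(U-U_\zeta(T)),\qquad U_\zeta(0)=\zeta.$$

For $|T|\le M^{-2}$ and $|U-\zeta|=1/M$, we have $|U^E-1|\gg1/M$ and $\Psi=U^E-1+O(M^{-2})$. By Rouché's theorem, each $U_\zeta$ is holomorphic and satisfies $|U_\zeta|\le2$ on $|T|\le M^{-2}$.

Let $\mathcal O=\mathbb Z[\eta]$. For every $k\ge1$, the element $\eta$ is a unit in $\mathcal O/b^k\mathcal O$, and $t$ is nilpotent there. Evaluation at $(t,u)$ therefore defines a homomorphism
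$$\pi_k:\mathbb Z[[T]][U]\to\mathcal O/b^k\mathcal O .$$
It sends $(1-T^2)^x\Phi_0$ to a unit. Hence $\pi_k(\Phi_1)=0$.

### 7.2. The auxiliary polynomial

Put $n=8\lceil D/r\rceil$ and $J=8E$. We seek $0\ne G\in\mathbb Z[T,U]$ with
$$\deg_TG<n,\qquad\deg_UG<J,\qquad G\in(\Phi_1,T^{4n}).$$
There are $8En$ unknowns and $4En$ linear conditions with integer coefficients. For $j<J$, the coefficients of the remainder of $U^j$ modulo $\Phi_1$ are bounded by $(1+3^E)^J$ on $|T|\le M^{-2}$. Cauchy's inequality and Siegel's lemma give a solution with $\log|G|\ll n\ell^6$.

Since $\pi_{4n}(G)=0$, the algebraic integer $\eta^{rn}G(t,u)$ lies in $b^{4n}\mathcal O$. As $gJ=16D\le2rn$, each of its conjugates has absolute value at most $e^{3nL+O(n\ell^6)}$. This is less than $b^{4n}$, by (11) and (15). Thus $G(t,u)=0$, and $\pi_k(G)=0$ for every $k$.

Consider the resultant
$$R(T)=\prod_{\zeta^E=1}G(T,U_\zeta(T))\in\mathbb Z[[T]].$$
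It lies in the ideal $(\Phi_1,G)$, so $\pi_k(R)=0$ for every $k$.

**Lemma 5.** *The series $R$ is nonzero, and $\operatorname{ord}_TR\ll(n+y)J^3$.*

*Proof.* Factor $G$ over $\mathbb C$. The factors depending only on $T$ contribute at most $En$ to $\operatorname{ord}_TR$, and a factor $U$ contributes nothing. There are at most $J$ other irreducible factors, counted with multiplicity.

Let $Z$ be one of these, and let $\mathcal X$ be the smooth projective model of $Z=0$. Its genus $\mathsf g$ is at most $nJ$. On $\mathcal X$, the function $T$ is nonconstant of degree less than $J$, and $U$ is nonzero of degree less than $n$.

*Step 1: $\Psi$ does not vanish identically on $\mathcal X$.* Suppose that on $\mathcal X$
$$U^E(1-T^2)^x=(1-T^yU^{-f})^2.\tag{21}$$
At any pole of $T$, of order $\beta$ say, let $\alpha$ be the order of $U$. If $\alpha\le0$, the left side of (21) has order at most $-2x\beta$ and the right side has order at least $-2y\beta$. This contradicts $y<x$.

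So $\alpha\ge1$, and comparing orders gives $(E+2f)\alpha=2(x-y)\beta$. Since $g(E+2f)=2r(x-y)$, this reads $r\alpha=g\beta$. Hence $r<gJ=16D$. By (14), $n\ll D/r\ll xM^{-\delta}$.

The function $U$ has a zero, so it has a pole. At that pole $T$ is finite, by what we have just shown. The right side of (21) therefore takes the value $1$ there. So $1-T^2$ vanishes there, and the pole of $U$ has order at least $x/E$. Thus
$$x<En\ll\ell^3xM^{-\delta},$$
which is false for large $M$.

*Step 2: the order of vanishing.* We use a Wronskian, as in Brownawell and Masser [BM]. The function $\Psi$ is a linear combination of
$$U^E(1-T^2)^x,\qquad1,\qquad T^yU^{-f},\qquad T^{2y}U^{-2f}.$$
Their zeros and poles lie in the set $\mathcal S$ of points where $U\in\{0,\infty\}$ or $T\in\{0,\pm1,\infty\}$. We have $|\mathcal S|\le2n+4J$.

Write $\Psi=\sum_{i=1}^kc_i\psi_i$, where the $\psi_i$ are linearly independent members of this list and the constants $c_i$ are nonzero. Put $d=\binom k2\le6$. In a local parameter $v$, the expression
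$$\omega=\frac{\operatorname{Wr}(\psi_1,\dots,\psi_k)}{\psi_1\cdots\psi_k}\,(dv)^d$$
defines a nonzero meromorphic $d$-fold differential on $\mathcal X$. Its divisor has degree $d(2\mathsf g-2)$. Its poles lie in $\mathcal S$ and have order at most $d$.

Let $P$ be a point of $\mathcal X$ with $T(P)=0$ and $U(P)^E=1$. Replacing $\psi_1$ by $\Psi/c_1$ in the Wronskian shows that
$$\operatorname{ord}_P\omega\ge\operatorname{ord}_P\Psi-\operatorname{ord}_P\psi_1-d.$$
Consequently
$$\operatorname{ord}_P\Psi\le\operatorname{ord}_P\psi_1+d(2\mathsf g-2+|\mathcal S|)\le2y\operatorname{ord}_PT+O(nJ).$$

Near $(0,\zeta)$, the function $\Psi$ is a unit times $U-U_\zeta(T)$. So $\operatorname{ord}_TZ(T,U_\zeta(T))$ is the intersection number of $Z=0$ and $\Psi=0$ at $(0,\zeta)$. That number is the sum of $\operatorname{ord}_P\Psi$ over the points $P$ above $(0,\zeta)$.

Summed over all $\zeta$, these points satisfy $\sum_P\operatorname{ord}_PT<J$. Hence $Z$ contributes $O(yJ+nJ^2)$ to $\operatorname{ord}_TR$. Summing over the factors proves the lemma. ∎

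### 7.3. End of the proof

Write $R=R_0T^m+\cdots$, where $R_0$ is a nonzero integer. From $\pi_{m+1}(R)=0$ we get $R_0b^m\in b^{m+1}\mathcal O$. So $b$ divides $R_0$.

On $|T|\le M^{-2}$ we have $|R(T)|\le e^{O(n\ell^9)}$. Cauchy's inequality and Lemma 5 give
$$B\le\log|R_0|\ll n\ell^9+m\ell\ll(n+y)\ell^{10}.$$
By (11) and (14), $n+y\ll M^{1-\delta}$. But $B\gg M$ by (11) and (15). This is a contradiction for large $M$.

Both cases are impossible. So $L=\frac12\log c^r$ is bounded by an effectively computable absolute constant, and Theorem 1 is proved. ∎
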